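\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsfonts,latexsym}
\usepackage[margin=1in]{geometry}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{remark}[thrm]{Remark}
\numberwithin{equation}{section}

\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\LL{\mathbb{L}}
\def\M{\mathcal{M}}
\def\d{\mathrm{d}}
\def\i{\mathrm{i}}

\begin{document}
\allowdisplaybreaks

\title{\Large\bf Log-periodic corrections for the maximum of a lattice branching random walk}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M_n$ be the maximal position at time $n$ in a supercritical branching random walk on $\Z$ with speed $v$. Under an exponential moment condition, we determine the law of $M_n$ up to an error $o(n^{-1/2})$. The leading term gives the lattice analogue, left open by A\"{\i}d\'ekon [Ann.\ Probab., 2013], of his limit theorem. The next term was predicted to be universal by Ebert and van Saarloos [Physica D, 2000]. We prove their prediction for every irrational $v$, and we show that it is false in general. For rational $v$, their constant has to be replaced by an explicit periodic function of $\log n$. This function is non-constant for a simple nearest-neighbour walk and for a dense set of reproduction laws.
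\end{abstract}

\section{Introduction and main results}

\subsection{Introduction}

A branching random walk on $\Z$ starts from one particle at the origin. In each generation, every particle is replaced by a random number $N$ of children, displaced from their parent by integers $\xi_1,\dots,\xi_N$. Different particles use independent copies of $(N;\xi_1,\dots,\xi_N)$, but the displacements within a family may be dependent. Let $M_n$ be the largest position in generation $n$, with $\max\emptyset=-\infty$, and put $\psi(s):=\log\E\sum_i e^{s\xi_i}$. We assume that $1<\E N<\infty$ and that, for some $\theta>0$,
\begin{equation}\label{H}
\E\Big(N\sum_i e^{s\xi_i}\Big)<\infty\ \mbox{ for all $s$ near $\theta$},\qquad \theta\psi'(\theta)=\psi(\theta).
\end{equation}
We also assume that the possible displacements do not all lie in one residue class modulo an integer $d\ge2$. An affine change of coordinates always achieves this. Set
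\[
v:=\psi'(\theta),\qquad \sigma^2:=\theta^2\psi''(\theta).
\]

Hu and Shi \cite{HS} and Addario-Berry and Reed \cite{AR} showed that $M_n$ is located near $vn-\frac{3}{2\theta}\log n$, as Bramson \cite{Br} had done for branching Brownian motion. For non-lattice displacements, A\"{\i}d\'ekon \cite{Ai} proved that the centred maximum converges in law; see also \cite{BDZ}. He asked whether an analogous result holds in the lattice case \cite[Remark 2]{Ai}.

The function $k\mapsto\P(M_n\ge k)$ solves a finite difference equation of Fisher--KPP type. By a formal calculation, Ebert and van Saarloos \cite{EvS} predicted that the front of such an equation is located at
\begin{equation}\label{EvS}
vn-\frac{3}{2\theta}\log n+\mathrm{const}-\frac{3\sqrt{2\pi}}{\theta\sigma\sqrt n}+o(n^{-1/2}).
\end{equation}
They argued that the term of order $n^{-1/2}$ is universal, in the sense that it depends only on the linearized equation, and they included finite difference equations in this claim. For the Fisher--KPP partial differential equation, the prediction was proved by Nolen, Roquejoffre and Ryzhik \cite{NRR}. In that setting the next term, of order $(\log t)/t$, was found by Berestycki, Brunet and Derrida \cite{BBD} and proved by Graham \cite{Gr}. For lattice equations in continuous time, the logarithmic delay and the convergence to a wave are studied in \cite{BFRZ,Hu}. We know of no earlier rigorous result on \eqref{EvS} when both space and time are discrete.

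In this paper we decide when \eqref{EvS} holds for lattice branching random walks. The answer depends on the arithmetic nature of $v$. If $v$ is irrational, the prediction is correct, and no Diophantine condition is needed. If $v$ is rational, there is a second term of order $n^{-1/2}$. It oscillates periodically in $\log n$, and it is not determined by the linearized equation. Our proof also answers A\"{\i}d\'ekon's question under \eqref{H}, and it does not use his theorem.

\subsection{Main results}

Let $X_u$ be the position of a particle $u$. The following facts are due to Biggins and Kyprianou \cite{BK04,BK05}; see also \cite{BIM}. The derivative martingale $\sum_{|u|=n}(vn-X_u)e^{\theta(X_u-vn)}$ converges almost surely to a finite non-negative limit, which is positive exactly on the event of survival. For a suitable constant multiple $D$ of this limit, the function
\begin{equation}\label{U}
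U(y):=1-\E\exp(-De^{-y})\quad\mbox{satisfies}\quad U(y)\sim ye^{-y}\ \mbox{ as }y\to\infty .
\end{equation}

\begin{thrm}\label{thm1}
There exists $C_*\in\R$ such that, with $y_{n,k}:=\theta(k-vn)+\frac32\log n-C_*$,
\[
\sup_{k\in\Z}\big|\P(M_n\ge k)-U(y_{n,k})\big|=O(n^{-1/2}).
\]
\end{thrm}

We will see in Lemma \ref{tail} that
\[
e^yU(y)=y+a(y)+o(1),\qquad y\to\infty .
\]
If $v$ is irrational, then $a$ is a constant. If $v=p/q$ in lowest terms, with $q\ge1$, then $a$ is a real analytic function of period $\ell:=\theta/q$. In this case we write $a(y)=\sum_{j\in\Z}a_je^{\i\omega_jy}$ with $\omega_j:=2\pi j/\ell$, and we define
\begin{equation}\label{Omega}
\Omega(y):=\sqrt2\,\sum_{j\ne0}a_j\,\frac{\Gamma(-\frac12+\frac32\i\omega_j)}{\Gamma(-1+\frac32\i\omega_j)}\,e^{\i\omega_jy}.
\end{equation}
The function $\Omega$ is real, smooth and $\ell$-periodic, and it has mean zero. It vanishes identically if and only if $a$ is constant.

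\begin{thrm}\label{thm2}
(i) If $v$ is irrational, then
\begin{equation}\label{irr}
\sup_{k\in\Z}\Big|\P(M_n\ge k)-U\Big(y_{n,k}+\frac{3\sqrt{2\pi}}{\sigma\sqrt n}\Big)\Big|=o(n^{-1/2}).
\end{equation}
(ii) If $v$ is rational, then
\begin{equation}\label{rat}
\sup_{k\in\Z}\Big|\P(M_n\ge k)-U\Big(y_{n,k}+\frac{3\sqrt{2\pi}+\Omega(\frac32\log n-C_*)}{\sigma\sqrt n}\Big)\Big|=o(n^{-1/2}).
\end{equation}
\end{thrm}

The next theorem shows that the oscillation is really present. Given a reproduction law $\mathcal L$, an integer $J\ge2$ and $\varepsilon\in(0,1)$, define a law $\mathcal L_{J,\varepsilon}$ as follows. With probability $1-\varepsilon$, a particle reproduces according to $\mathcal L$. With probability $\varepsilon/J$, it produces $J$ independent families of law $\mathcal L$. Otherwise it has no children. The new law satisfies our assumptions with the same $\psi$, so it has the same $\theta$, $v$ and $\sigma$.

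\begin{thrm}\label{thm3}
(i) For every law $\mathcal L$ with rational speed there exists $J\ge2$ such that $\Omega\not\equiv0$ for $\mathcal L_{J,\varepsilon}$, for all sufficiently small $\varepsilon>0$.

(ii) Suppose that a particle has one child displaced by $+1$ with probability $1/6$, one child displaced by $-1$ with probability $2/3$, and two children at its own site with probability $1/6$. Then $v=0$ and $\Omega\not\equiv0$.

(iii) If $v$ is rational and $\Omega\not\equiv0$, then there is no continuous function $U^*$ and no constant $c$ for which
\[
\sup_{k\in\Z}\Big|\P(M_n\ge k)-U^*\Big(y_{n,k}+\frac{c}{\sigma\sqrt n}\Big)\Big|=o(n^{-1/2}).
\]
\end{thrm}

Thus \eqref{EvS} cannot be repaired by changing the constant or the limiting profile. Our last result says that the error in \eqref{irr} is optimal. In particular, even for irrational speeds, the next correction need not be of order $(\log n)/n$.

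\begin{thrm}\label{thm4}
For every positive sequence $\varepsilon_n\to0$, there is a reproduction law satisfying our assumptions, with displacements in $\{-1,0,1\}$ and irrational speed, for which the left-hand side of \eqref{irr} is not $O(\varepsilon_nn^{-1/2})$.
\end{thrm}

\begin{remark}
Condition \eqref{H} is stronger than the moment conditions of \cite{Ai}, and we make no claim under those conditions alone. We also do not know whether $\Omega\not\equiv0$ for every law with rational speed. Periodic functions that are nearly constant are familiar from the theory of Galton--Watson limits, see \cite{BB}.
\end{remark}

Our strategy comes from the work of Hou, Ren and Song \cite{HRS} on the number of particles in a branching Brownian motion with absorption. They condition on a much earlier time and expand the killed Gaussian kernel by Mehler's formula. Only odd Hermite polynomials survive, and the corresponding coefficients are convergent martingales. We apply this idea to the difference between $\P(M_n\ge k)$ and an explicit approximation. After an exponential change of scale, this difference is transported by a killed random walk (Lemmas \ref{duhamel} and \ref{dirichlet}). Its first Hermite coefficient is almost conserved, and we choose $C_*$ so that this coefficient tends to zero (Proposition \ref{key}). Since the second Hermite polynomial is absent, the term of order $n^{-1/2}$ is then decided by the position of the effective absorbing boundary. For rational $v$, the logarithmic delay drags this boundary slowly across the fixed lattice $\ell\Z$, and this produces $\Omega$.

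Three other ideas are borrowed. The comparison with a Dirichlet problem through an approximate solution comes from \cite{HNRR,NRR}. The role of the singularity $z^2\log z$ in the Laplace variable was observed in \cite{BBD}. The proof of Theorem \ref{thm3}(ii) adapts Ushiki's argument \cite{Us} on saddle connections of entire maps.

We write $f\lesssim g$ if $f\le Cg$ for a constant $C$ that does not depend on the time and space variables, and $x_\pm:=\max(\pm x,0)$.

\section{Preliminaries}

\subsection{The spine walk and linearization}

Put $V_i:=\theta(\xi_i-v)$ and $\LL_n:=\theta(\Z-vn)$. For $x=\theta(k-vn)\in\LL_n$, define
\[
u_n(x):=\P(M_n\ge k),\qquad w_n(x):=e^xu_n(x).
\]
Consider the operators
\[
Qu(x):=\E\Big(1-\prod_i\big(1-u(x-V_i)\big)\Big),\qquad Pf(x):=\E\sum_ie^{V_i}f(x-V_i).
\]
They act on functions on $\R$, and they map functions on $\LL_n$ to functions on $\LL_{n+1}$. The branching property gives $u_{n+1}=Qu_n$ and $QU=U$. By \eqref{H}, $P$ is the transition operator of a centred random walk $(S_j)$, whose steps have variance $\sigma^2$ and some exponential moments. Up to a sign, it is the walk of the spine. For $z$ near $0$,
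\begin{equation}\label{Lambda}
Pe^{-z\,\cdot}=e^{\Lambda(z)}e^{-z\,\cdot},\qquad \Lambda(z):=\log\E\sum_ie^{(1+z)V_i}=\frac{\sigma^2z^2}{2}+O(|z|^3).
\end{equation}

For functions $u,\tilde u$ with values in $[0,1]$, put
\[
\kappa_i(x):=\int_0^1\prod_{j\ne i}\Big(1-\big(\lambda u+(1-\lambda)\tilde u\big)(x-V_j)\Big)\d\lambda,\qquad
K[u,\tilde u]f(x):=\E\sum_ie^{V_i}\kappa_i(x)f(x-V_i).
\]
Then $0\le K[u,\tilde u]\le P$ as kernels, and
\begin{equation}\label{lin}
e^x(Qu-Q\tilde u)(x)=K[u,\tilde u]\big(e^{\,\cdot}(u-\tilde u)\big)(x).
\end{equation}
Taking $\tilde u=0$ gives $w_n\le P^nw_0$. Hence, by \eqref{Lambda} with $z=n^{-1/2}$,
\begin{equation}\label{apriori}
w_n\le1\ \mbox{ for all }n,\qquad w_n(x)\lesssim e^{-x_+/\sqrt n}\ \mbox{ for large }n .
\end{equation}

Fix $\delta\in(0,1/4)$ such that $\E(N\sum_ie^{V_i+3\delta|V_i|})<\infty$. Replacing both $V_i$ and $V_j$ by their maximum, we see that
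\begin{equation}\label{pair}
\E\sum_{i,j}e^{V_i+2\delta|V_i|+\delta V_j}<\infty .
\end{equation}

\begin{lemma}\label{kill}
Let $K=K[u,\tilde u]$.

(i) If $u(x),\tilde u(x)\lesssim e^{-\delta x}$, then $1-\kappa_i(x)\lesssim e^{-\delta x}\sum_je^{\delta V_j}$. If in addition $|f(x)|\le(1+|x-x_0|)^p$ for some $p\ge0$ and $x_0\in\R$, then $|(P-K)f(x)|\lesssim(1+|x-x_0|)^pe^{-\delta x}$.

(ii) For every $y_0$ there exists $c(y_0)>0$ with the following property. If one of $u,\tilde u$ equals $U(\cdot-\mu)$, then $K1(x)\le1-c(y_0)$ for $x\le\mu+y_0$.
\end{lemma}
\textbf{Proof: } Part (i) follows from $1-\prod_j(1-t_j)\le\sum_jt_j$ and \eqref{pair}. For (ii), note that $1-\kappa_i(x)\ge\frac12U(y_0-V_j)>0$ for every $j\ne i$, and that $\P(N\ge2)>0$.
\hfill$\Box$

\subsection{Some useful facts}

\begin{lemma}\label{green}
Let $K^{(1)},K^{(2)},\dots$ be non-negative kernels bounded by $P$. Suppose that for every $y_0$ there exists $c(y_0)>0$ such that $K^{(j)}1(y)\le1-c(y_0)$ for all $j$ and all $y\le y_0$. Put $\mathcal K_j:=K^{(1)}\cdots K^{(j)}$ and $\mathcal K_0:=I$. Then, for all $R\ge1$, $j\ge1$ and $y$,
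\[
\sum_{i\ge0}\mathcal K_i1_{(-\infty,R]}(y)\lesssim R^2,\qquad
\sum_{i<j}\mathcal K_i1(y)\lesssim(1+y_+)\sqrt j,\qquad
\mathcal K_j1(y)\lesssim\frac{1+y_+}{\sqrt j}.
\]
\end{lemma}
\textbf{Proof: } We may assume that $R\ge1/\delta$. Put $F_1(y):=R^2(1-e^{-y/R})$, $F_2(y):=R(1-e^{-\delta y})$ and $F:=(F_1)_++(F_2)_+$. The negative parts of $F_1$ and $F_2$ are $\lesssim Re^{-2\delta y}$. So \eqref{Lambda} gives, with constants $c,C>0$ independent of $R$,
\[
PF(y)-F(y)\le-ce^{-y/R}-cRe^{-\delta y}+CRe^{-2\delta y},\qquad y\ge0 .
\]
Hence there is $y_0$, independent of $R$, such that $PF-F\le-ce^{-y/R}$ on $[y_0,\infty)$. On $(-\infty,y_0]$ we have $PF\lesssim R$. For a large constant $C'$, the function $f:=F+C'R$ therefore satisfies $K^{(j)}f\le f-c'1_{(-\infty,R]}$ with $c'>0$. By iteration,
\[
\mathcal K_jf(y)+c'\sum_{i<j}\mathcal K_i1_{(-\infty,R]}(y)\le f(y)\lesssim R\big(1+\min(y_+,R)\big).
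\]
This proves the first bound. Since $f\gtrsim R^2$ on $(R,\infty)$, it also gives $\mathcal K_i1_{(R,\infty)}(y)\lesssim(1+y_+)/R$. The choice $R=\sqrt j/\delta$ yields the second bound. The third follows because $\mathcal K_i1$ is non-increasing in $i$.
\hfill$\Box$

\medskip
Let $\phi$ be the standard normal density and $\tau_t:=\sigma\sqrt t$. The semigroup of a Brownian motion with variance $\sigma^2$, killed at $0$, is
\[
T_tf(x):=\frac{1_{\{x>0\}}}{\tau_t}\int_0^\infty\Big(\phi\Big(\frac{x-x'}{\tau_t}\Big)-\phi\Big(\frac{x+x'}{\tau_t}\Big)\Big)f(x')\,\d x' .
\]
Define
\[
\|f\|_n:=\sup_xe^{x_+/\sqrt n}|f(x)|,\qquad \M(f):=\int_0^\infty xf(x)\,\d x,\qquad e_t(x):=\frac{x_+}{\tau_t^3}\,\phi\Big(\frac x{\tau_t}\Big).
\]
Then $|\M(f)|\le n\|f\|_n$, $\M(e_t)=1/2$ and $\|e_n\|_n\lesssim1/n$. The kernel of $T_t$ is symmetric and fixes the function $x_+$, so $\M(T_tf)=\M(f)$. When we apply these objects to a function on $\LL_n$, we first extend it to be constant on each interval $[x,x+\theta)$, $x\in\LL_n$. This extension commutes with $P$.

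The next lemma is a version of the expansion used in \cite{HRS}.

\begin{lemma}\label{mehler}
For all $n\ge4m\ge4$, we have $\|T_{n-m}f-2\M(f)e_n\|_n\lesssim(m/n)^2\|f\|_m$.
\end{lemma}
\textbf{Proof: } For $x,x'>0$, put $z:=x/\tau_n$ and $z':=x'/\tau_m$. With $H_j$ the Hermite polynomials, Mehler's formula reads
\[
k(\varrho):=\frac1{\sqrt{1-\varrho^2}}\,\phi\Big(\frac{z-\varrho z'}{\sqrt{1-\varrho^2}}\Big)=\phi(z)\sum_{j\ge0}\frac{\varrho^j}{j!}H_j(z)H_j(z').
\]
The kernel of $T_{n-m}$ equals $\tau_n^{-1}(k(\varrho)-k(-\varrho))$ with $\varrho=\sqrt{m/n}\le1/2$. The even terms cancel, and the term $j=1$ is $2x'e_n(x)$. For $|\varrho|\le1/2$, direct differentiation gives
\[
|k'''(\varrho)|\lesssim(1+z')^3e^{-(z-\varrho z')^2/4}\lesssim(1+z')^3e^{-\sigma z+\sigma z'/2}.
\]
By Taylor's formula, the rest of the kernel is $\lesssim\tau_n^{-1}(m/n)^{3/2}(1+z')^3e^{-x/\sqrt n}e^{x'/(2\sqrt m)}$. We integrate this bound against $\|f\|_me^{-x'/\sqrt m}$.
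\hfill$\Box$

\subsection{The tail of the travelling wave}

Put $W(y):=e^yU(y)$. For irrational $v$, the convergence of $W(y)-y$ can also be deduced from \cite{BIM}.

\begin{lemma}\label{tail}
We have $W(y)=y+a(y)+\rho(y)$, where $\rho(y)\to0$ and $\rho'(y)\to0$ as $y\to\infty$. If $v$ is irrational, then $a$ is constant. If $v$ is rational, then $a$ is $\ell$-periodic and $|a_j|\lesssim e^{-|\omega_j|}$.
\end{lemma}
\textbf{Proof: } The function $W$ is analytic for $|\mathrm{Im}\,y|<\pi/2$, and
\begin{equation}\label{Wprime}
W'(y)=e^y\,\E\chi(De^{-y}),\qquad\chi(s):=1-e^{-s}-se^{-s}.
\end{equation}
So $W$ is increasing on $\R$. Moreover $W(y)\le e^y$ and $W(y)\lesssim1+y_+$. Lemma \ref{kill}(i) and \eqref{Lambda} show that $g:=PW-W=(P-K[U,0])W$ satisfies $0\le g(y)\lesssim e^{-\delta|y|/2}$.

\textbf{Step 1:} We prove convergence on the real line. Let $P_+$ and $P_-$ be the transition operators of the weak ascending and strict descending ladder heights of $S$. These heights have all moments, and $I-P=(I-P_+)(I-P_-)$ by the Wiener--Hopf factorization \cite[Section XII.3]{Fe}. Taking Fourier transforms, we see that the support of each ladder height generates the same closed group as the support of a step of $S$. This group is $\R$ if $v$ is irrational, and $\ell\Z$ otherwise.

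Put $h:=(I-P_-)W\ge0$. Then $P_+h=h+g$, so $\Pi:=h+\sum_{j\ge0}P_+^jg$ is a non-negative continuous solution of $P_+\Pi=\Pi$. The only real exponential fixed by $P_+$ is the constant one. By Deny's theorem \cite{De}, $\Pi$ is therefore invariant under the group above. The function $f:=h-\Pi1_{[0,\infty)}$ is continuous away from $0$ and decays exponentially at $\pm\infty$. Since $W(-\infty)=0$,
\[
W(y)=\sum_{j\ge0}P_-^jh(y)=\Pi(y)\,\mathcal R([0,y])+\int f(y-z)\,\mathcal R(\d z),\qquad y\ge0,
\]
where $\mathcal R$ is the renewal measure of the absolute value of the descending ladder height. By \eqref{U}, $\Pi$ is identically equal to the mean of this variable. We now apply the two-term expansion of the renewal function and the key renewal theorem \cite[Chapter XI]{Fe}. If $v$ is irrational, they show that $W(y)-y$ converges as $y\to\infty$. If $v$ is rational, they show that $W(y+j\ell)-y-j\ell$ converges as $j\to\infty$, for each $y$. Call the limit $a(y)$.

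\textbf{Step 2:} We extend the convergence to a strip. By Step 1 and monotonicity, $W(y+1)-W(y)$ is bounded. Then \eqref{Wprime} gives $\P(D>x)\lesssim1/x$. Since $|\chi(s)|\lesssim\min(1,|s|^2)$ for $|\arg s|\le5/4$, it follows that $W'$ is bounded on the strip $|\mathrm{Im}\,y|\le5/4$. By Vitali's theorem, the translates of $W(y)-y$ considered in Step 1 converge locally uniformly in the open strip. Hence $\rho,\rho'\to0$, and $a$ is analytic in this strip. The bound on $a_j$ follows by shifting the contour of integration.
\hfill$\Box$

\section{Proofs of the main results}

When $v$ is irrational, we put $a_0:=a$, $\omega_0:=0$ and $\Omega:=0$. All Fourier series below then reduce to the term $j=0$, and ``periodic'' means constant. In both cases,
\begin{equation}\label{inv}
a(x+y)=a(y)\qquad\mbox{for all }n\ge0,\ x\in\LL_n,\ y\in\R .
\end{equation}
Fix $\alpha\in\R$, to be chosen in Proposition \ref{key}, and put
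\[
s_t:=\alpha-3\log\tau_t .
\]
In Sections \ref{sec-app} and \ref{sec-herm}, constants may depend on $\alpha$, and all times are large unless stated otherwise.

\subsection{An approximate solution}\label{sec-app}

Let $\mathcal C_\infty$ be the contour formed by the two rays $\arg z=\pm\pi/3$, oriented upwards, and let $\mathcal C_r$ be its part in $\{|z|\le r\}$. Rotating the rays onto the imaginary axis, we find that for $\mathrm{Re}\,\lambda>-1$,
\[
I(\lambda):=\frac1{2\pi\i}\int_{\mathcal C_\infty}\zeta^\lambda e^{\zeta^2/2}\,\d\zeta=\frac{\cos(\pi\lambda/2)}{\pi}\int_0^\infty x^\lambda e^{-x^2/2}\,\d x=\frac{2^{(\lambda-1)/2}}{\Gamma(\frac{1-\lambda}2)}.
\]
In particular $I(1)=I(3)=I(5)=0$, $I(2)=-1/\sqrt{2\pi}$ and $I'(3)=1$. Write $\Lambda(z)=\sigma^2z^2\Lambda_0(z)$, where $\Lambda_0(z)=\frac12+\beta z+\cdots$. Fix $r\in(0,\delta)$ such that $\Lambda_0$ is analytic and $|\Lambda_0-\frac12|\le\frac18$ on $\{|z|\le r\}$. Define $b(y):=\sum_jb_je^{\i\omega_jy}$ by
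\begin{equation}\label{bj}
b_jI(2-3\i\omega_j)=\frac{a_j}{\sqrt{2\pi}}-\big(3I'(2)+\beta I(4)\big)1_{\{j=0\}}.
\end{equation}
By Lemma \ref{tail} and Stirling's formula, $|b_j|\lesssim e^{-(1+3\pi/4)|\omega_j|}$. Since $1+3\pi/4>\pi$, the series for $b$ and for its derivatives converge absolutely and uniformly on $|\mathrm{Im}\,y|\le\pi$. We may thus set
\[
G(t,x):=\frac{\sqrt{2\pi}\,e^\alpha}{2\pi\i}\int_{\mathcal C_r}\mathcal A(z)e^{-zx+t\Lambda(z)}\,\d z,\qquad
\mathcal A(z):=z\big(1+z\,b(-\alpha-3\log z)\big)e^{z(\alpha+3\log z)} .
\]
This function is real. By \eqref{Lambda} and the choice of $r$,
\begin{equation}\label{exact}
PG(t,\cdot)=G(t+1,\cdot),\qquad|G(t,x)|\lesssim e^{\delta x_-}.
\end{equation}

\begin{lemma}\label{outer}
(i) The functions $e^{-s_t}G(t,s_t)$ and $e^{-s_t}\partial_xG(t,s_t)$ have asymptotic expansions of every order in powers of $1/\tau_t$, whose coefficients are smooth periodic functions of $s_t$. They begin with
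\[
e^{-s_t}G(t,s_t)=a(-s_t)+O(\tau_t^{-1}),\qquad
e^{-s_t}\partial_xG(t,s_t)=1-\frac{3\sqrt{2\pi}+\Omega(-s_t)}{\tau_t}+O(\tau_t^{-2}).
\]
(ii) For all $y\in\R$, $|\partial_x^2G(t,s_t+y)|\lesssim t^{-5/2}(1+|y|)e^{\delta y_-}$.

\noindent
(iii) For all $x\ge s_t$, $|G(t,x)-\sqrt{2\pi}\,e^\alpha e_t(x)|\lesssim t^{-3/2}(\log t)\,e^{-x_+/\sqrt t}$.
\end{lemma}
\textbf{Proof: } Write $s=s_t$ and $\tau=\tau_t$. The substitution $z=\zeta/\tau$ gives
\begin{equation}\label{scaled}
\partial_x^kG(t,s+y)=(-1)^k\sqrt{2\pi}\,e^s\tau^{1-k}\cdot\frac1{2\pi\i}\int_{\mathcal C_{r\tau}}\zeta^{k+1}Y(1/\tau,\zeta)\,\d\zeta,
\end{equation}
where
\[
Y(\epsilon,\zeta):=\big(1+\epsilon\zeta\,b(-s-3\log\zeta)\big)\exp\big(\epsilon\zeta(3\log\zeta-y)+\zeta^2\Lambda_0(\epsilon\zeta)\big).
\]
For $\zeta\in\mathcal C_{r\tau}$ and $0\le\epsilon\le1/\tau$, we have $\mathrm{Re}(\zeta^2\Lambda_0(\epsilon\zeta))\le-|\zeta|^2/8$, $|\epsilon\zeta|\le\delta$ and $\mathrm{Re}\,\zeta\ge0$. Hence, for each $p\ge0$,
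\[
|\partial_\epsilon^pY(\epsilon,\zeta)|\lesssim(1+|y|)^pe^{\delta y_-}e^{-|\zeta|^2/9}.
\]
We apply Taylor's formula in $\epsilon$, with $s$ fixed, and extend the integral of each Taylor coefficient to $\mathcal C_\infty$ at an exponentially small cost. For $y=0$ this gives the expansions in (i). The last factor in \eqref{scaled} is then
\[
I(k+1)+\frac1\tau\Big(3I'(k+2)+\beta I(k+4)+\sum_jb_jI(k+2-3\i\omega_j)e^{-\i\omega_js}\Big)+O(\tau^{-2}).
\]
The cases $k=0$ and $k=1$, together with \eqref{bj} and \eqref{Omega}, give the two formulas in (i). For (ii), we take $k=2$, use Taylor's formula with a first-order remainder, and recall that $I(3)=0$.

For (iii), replace the part $\mathcal C_{2/\sqrt t}$ of the contour by the vertical segment with the same endpoints. On the new contour $\mathrm{Re}\,z\ge t^{-1/2}$, and for some $c>0$,
\[
\big|\mathcal A(z)e^{t\Lambda(z)}-ze^{\tau^2z^2/2}\big|\lesssim\big(|z|^2\log t+t|z|^4\big)e^{-ct|z|^2}.
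\]
Moreover $|e^{-zx}|\le e^{-x/\sqrt t}$ if $x\ge0$, and $|e^{-zx}|\lesssim e^{ct|z|^2/2}$ if $s\le x<0$. Up to the stated error, $G(t,x)/(\sqrt{2\pi}e^\alpha)$ is therefore
\[
\frac1{2\pi\i}\int_{\mathcal C_\infty}ze^{-zx+\tau^2z^2/2}\,\d z=\frac x{\tau^3}\,\phi\Big(\frac x\tau\Big).
\]
This equals $e_t(x)$ for $x\ge0$, and it is $O(t^{-3/2}\log t)$ for $s\le x<0$.
\hfill$\Box$

\medskip
We now attach to $G$ the travelling wave that has the same slope. Define
\[
\mu_n:=\log\partial_xG(n,s_n),\qquad\nu_n:=e^{\mu_n}\big(s_n-\mu_n+a(-\mu_n)\big)-G(n,s_n).
\]
By Lemma \ref{outer}(i),
\begin{equation}\label{mu}
\mu_n=s_n-\frac{3\sqrt{2\pi}+\Omega(-s_n)}{\sigma\sqrt n}+O(n^{-1}).
\end{equation}
The same lemma gives $\nu_n=e^{s_n}\big(\tau_n^{-1}c_1(s_n)+\tau_n^{-2}c_2(s_n)\big)+O(n^{-3})$, with $c_1$ and $c_2$ smooth and periodic. Consequently
\begin{equation}\label{incr}
\mu_{n+1}-\mu_n=O(n^{-1}),\qquad\nu_n=O(n^{-2}),\qquad\nu_{n+1}-\nu_n=O(n^{-3}).
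\end{equation}
Until the end of Section \ref{sec-herm} we write $y:=x-s_n$. Put
\[
U_n(x):=U(x-\mu_n),\qquad E_n(x):=G(n,x)-G(n,s_n)-e^{\mu_n}y,\qquad\bar E_n(x):=E_n(x)1_{\{y\ge0\}}.
\]
By Lemma \ref{outer}(ii),
\begin{equation}\label{E}
|E_n(x)|\lesssim n^{-5/2}(1+|y|)^3e^{\delta y_-}.
\end{equation}
By Lemma \ref{tail} and \eqref{inv},
\begin{equation}\label{match}
e^xU_n(x)+E_n(x)=G(n,x)+\nu_n+e^{\mu_n}\rho(x-\mu_n),\qquad x\in\LL_n\cup\LL_{n+1}.
\end{equation}
Our approximation of $w_n$, and its error, are
\[
\widehat w_n(x):=e^xU_n(x)+\bar E_n(x),\qquad d_n(x):=w_n(x)-\widehat w_n(x),\qquad x\in\LL_n .
\]
Let $K_n:=K[u_n,U_n]$ and $K_{m,n}:=K_{n-1}\cdots K_m$, with $K_{n,n}$ the identity. Both parts of Lemma \ref{kill} apply to $K_n$, uniformly in $n$. Since $s_j$ is decreasing, Lemma \ref{green} applies to $K_{n-1},K_{n-2},\dots,K_m$ in the variable $y$.

\begin{lemma}\label{duhamel}
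Fix $A>1$. Uniformly in $n/A\le m\le n$ and $x\in\LL_n$,
\[
|d_n(x)-K_{m,n}d_m(x)|\le o(n^{-2})\min(1+y_+,\sqrt n).
\]
\end{lemma}
\textbf{Proof: } Since $QU_n=U_n$, \eqref{lin} gives $d_{n+1}=K_nd_n+r_n$, where
\[
r_n(x):=e^x\big(U_n(x)-U_{n+1}(x)\big)+K_n\bar E_n(x)-\bar E_{n+1}(x).
\]
By \eqref{incr}, \eqref{E} and the inequality $|U'|\le U$, we have $|r_n(x)|\lesssim n^{-5/2}(1+y_+)^3$. For $y>\log^2n$, we use \eqref{exact}, \eqref{match} and the fact that $P$ fixes affine functions to write
\begin{align*}
r_n(x)={}&\nu_n-\nu_{n+1}+e^{\mu_n}\rho(x-\mu_n)-e^{\mu_{n+1}}\rho(x-\mu_{n+1})\\
&-P(E_n-\bar E_n)(x)-(P-K_n)\bar E_n(x).
\end{align*}
The first line is $o(n^{-5/2})$, by \eqref{incr} and because $\rho,\rho'\to0$. The second line is $\lesssim e^{-2\delta y}+(1+y)^3e^{-\delta x}$, by \eqref{E} and Lemma \ref{kill}(i). Thus, uniformly in $x$,
\[
|r_n(x)|\le o(n^{-5/2})+Cn^{-5/2}(\log n)^61_{\{y\le\log^2n\}}.
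\]
Now $d_n-K_{m,n}d_m=\sum_{j=m}^{n-1}K_{j+1,n}r_j$. By Lemma \ref{green} with $R=2\log^2n$, this sum is bounded in absolute value by
\[
o(n^{-5/2})\min\big((1+y_+)\sqrt n,\,n\big)+Cn^{-5/2}(\log n)^{10}.
\]
The assertion follows.
\hfill$\Box$

\subsection{Convergence of the first Hermite coefficient}\label{sec-herm}

\begin{lemma}\label{dirichlet}
Fix $A\ge4$. For $4m\le n\le Am$ and every function $f$ on $\LL_m$,
\[
\|K_{m,n}f-T_{n-m}f\|_n\le C_An^{-1/10}\|f\|_m .
\]
\end{lemma}
\textbf{Proof: } Assume that $\|f\|_m=1$. By \eqref{Lambda} and its Brownian analogue, both $|K_{m,n}f(x)|$ and $|T_{n-m}f(x)|$ are at most $C_Ae^{-x_+/\sqrt m}\le C_Ae^{-2x_+/\sqrt n}$. Taking a geometric mean, we see that it suffices to bound their difference by $O(n^{-1/5})$, uniformly in $x$. The function $T_{n-m}f$ has Lipschitz constant $O(n^{-1/2})$, so we may assume that $x\in\LL_n$.

Put $t:=n-m$, $t_2:=\lfloor\sqrt n\rfloor$, $t_1:=t-t_2$ and $L:=\log^2n$. Start the walk $S$ at $x$. Using independent randomness, let its $j$-th step, from $x'$ to $x''$, be fatal with probability $1-K_{n-j}(x',x'')/P(x',x'')$. Let $\zeta$ be the index of the first fatal step. Then
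\[
K_{m,n}f(x)=\mathbf E_x\big(f(S_t);\zeta>t\big).
\]
By the strong approximation theorem \cite{KMT}, there is a Brownian motion $B$ with variance $\sigma^2$, started at $x$, such that $\max_{j\le n}|S_j-B_j|\le L$ outside an event of probability $O(1/n)$. We discard this event. Let $\eta$ be the first time at which $B\le2L$, and consider three cases.

(a) The density of $\eta$ at time $s>0$ is $\lesssim1/s$, uniformly in $x$. So the event $\{t_1-\sqrt n\le\eta\le t\}$ has probability $O(n^{-1/2})$.

(b) If $\eta>t$, then $S$ stays above $L$ up to time $t$. By Lemma \ref{kill}(i), the probability that it does so and that $\zeta\le t$ is $O(ne^{-\delta L})$.

(c) Let $\eta<t_1-\sqrt n$. Outside an event of probability $O(Ln^{-1/4})$, $B$ reaches $(-\infty,-4L]$ by time $\eta+\sqrt n/2$, and then stays below $-2L$ for a time $L+2$. In that case at least $L$ of the first $t_1$ steps of $S$ start below $-L$. By Lemma \ref{kill}(ii), the probability that this happens and that $\zeta>t_1$ is at most $(1-c(0))^L$.

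Hence the three events $\{\zeta>t\}$, $\{\zeta>t_1\}$ and $\{\min_{[0,t_1]}B>0\}$ coincide up to probability $O(Ln^{-1/4})$. Put $F:=P^{t_2}f$. The steps of $S$ have span $\theta$, so the laws of $S_j$ and $S_j+\theta$ are at total variation distance $O(j^{-1/2})$, by the Mineka coupling \cite{Li}. Thus $|F(z)-F(z')|\lesssim(1+|z-z'|)n^{-1/4}$ for all $z,z'\in\R$. By the Markov property of the killed walk,
\[
K_{m,n}f(x)=\mathbf E_x\big(F(S_{t_1});\zeta>t_1\big)+O(Ln^{-1/4})=T_{t_1}F(x)+O(Ln^{-1/4}).
\]
Finally, extend the kernel of $T_s$ by $0$ to $x'\le0$. Its derivatives in $x'$ and in $s$ have $L^1(\d x')$-norms $O(s^{-1/2})$ and $O(s^{-1})$. Therefore $\|T_{t_1}F-T_{t_1}f\|_\infty\lesssim\sqrt{t_2/n}$ and $\|T_{t_1}f-T_tf\|_\infty\lesssim t_2/n$. All these errors are $O(n^{-1/5})$.
\hfill$\Box$

\begin{prop}\label{key}
The sequence $\M(w_n)$ converges to a limit in $(0,\infty)$. If $\alpha$ is chosen so that this limit equals $\sqrt{\pi/2}\,e^\alpha$, then $\|d_n\|_\infty=o(n^{-3/2})$.
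\end{prop}
\textbf{Proof: } \textbf{Step 1:} The function $d_n$ need not decay at $+\infty$, so we first modify it. For $x\in\LL_n$, let $f_n(x):=d_n(x)$ if $x\le\sqrt n$, and $f_n(x):=w_n(x)-G(n,x)$ otherwise. By \eqref{incr}, \eqref{match} and Lemma \ref{outer}(iii),
\begin{equation}\label{f}
\|f_n-d_n\|_\infty=o(n^{-3/2}),\qquad\|f_n-w_n+\sqrt{2\pi}\,e^\alpha e_n\|_n\lesssim n^{-3/2}\log n .
\end{equation}
In particular $\|f_n\|_n$ is bounded, by \eqref{apriori}. We claim that for each $A\ge4$, uniformly in $4m\le n\le Am$,
\begin{equation}\label{almost}
\|f_n-K_{m,n}f_m\|_n=o(n^{-3/2}).
\end{equation}
Put $h_j:=f_j-K_{m,j}f_m$ for $m\le j\le n$. By Lemma \ref{duhamel} and \eqref{f}, $\eta:=\max_j\|h_j\|_\infty=o(n^{-3/2})$. Let $x>2\sqrt n$. Lemma \ref{kill}(i) and \eqref{exact} give
\[
h_{j+1}(x)-K_jh_j(x)=f_{j+1}(x)-K_jf_j(x)=P\big(w_j-G(j,\cdot)-f_j\big)(x)+O(e^{-\delta x}).
\]
The function in parentheses vanishes on $(\sqrt n,\infty)$, and its value at any $x'$ is $O(e^{-\delta(x'-\sqrt n)})$. So the right-hand side is $O(e^{-\delta x/2})$, which is at most $n^{-3}e^{-x/\sqrt n}$. For $x\le2\sqrt n$ we simply use $|h_{j+1}(x)|\le e^2\eta\,e^{-x/\sqrt n}$. Since $h_m=0$, induction on $j$ yields
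\[
|h_j(x)|\le\big(e^2\eta+(j-m)n^{-3}\big)e^{(j-m)\Lambda(1/\sqrt n)}e^{-x/\sqrt n},\qquad x\in\LL_j .
\]
Together with $|h_n|\le\eta$, this proves \eqref{almost}.

\textbf{Step 2:} We prove that $\M(w_n)$ converges. Put $\M_n:=\M(f_n)$ and $\mathcal N_n:=n\|f_n\|_n$. Let $A\ge4$ be an integer and $Am\le n\le2Am$. By \eqref{almost}, Lemma \ref{dirichlet} and the identity $\M(T_tf)=\M(f)$,
\begin{equation}\label{rec1}
|\M_n-\M_m|\le C_Am^{-1/10}\mathcal N_m+o(m^{-1/2}).
\end{equation}
Using Lemma \ref{mehler} as well, we get
\[
\mathcal N_n\le C_0|\M_m|+\big(C_0/A+C_Am^{-1/10}\big)\mathcal N_m+o(m^{-1/2}),
\]
where $C_0$ does not depend on $A$. We fix $A$ so large that, for large $m$,
\begin{equation}\label{rec2}
\mathcal N_n\le C_0|\M_m|+\tfrac12(2A)^{-1/2}\mathcal N_m+o(m^{-1/2}).
\end{equation}
Then $Z_n:=\max(|\M_n|,\mathcal N_n/(2C_0))$ satisfies $Z_n\le(1+Cm^{-1/10})Z_m+m^{-1/2}$. Iterating with $m=\lfloor n/A\rfloor$ shows that $Z_n$ is bounded. For $n\le n'\le3n/2$, we can apply \eqref{rec1} to $n$ and to $n'$ with this same $m$, which gives $|\M_{n'}-\M_n|\lesssim n^{-1/10}$. Hence $\M_n$ converges. By \eqref{f},
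\begin{equation}\label{Mw}
\M(w_n)=\M_n+\sqrt{\pi/2}\,e^\alpha+o(1).
\end{equation}
So $\M(w_n)$, which does not depend on $\alpha$, has a finite limit.

\textbf{Step 3:} We show that this limit is positive. For $R>0$, consider the convex function
\[
\varphi(x):=\int_0^{(x-R)_+}(1-e^{-\delta z/2})\,\d z\le(x-R)_+ .
\]
With $\kappa_i$ the weights of $K[u_n,0]$, \eqref{lin} gives, for every $n\ge0$,
\[
\sum_{x\in\LL_{n+1}}\varphi(x)w_{n+1}(x)=\sum_{x\in\LL_n}w_n(x)\,\E\sum_ie^{V_i}\kappa_i(x+V_i)\varphi(x+V_i).
\]
Recall that $\E\sum_ie^{V_i}=1$ and $\E\sum_iV_ie^{V_i}=0$, and that some $V_i$ is positive with positive probability. By convexity, Lemma \ref{kill}(i) and \eqref{pair}, for $x\ge R$ the last expectation is at least
\[
\varphi(x)+ce^{-\delta(x-R)/2}-C(1+x-R)e^{-\delta x},
\]
where $c,C>0$ do not depend on $R$ or $n$. If $R$ is large, this is at least $\varphi(x)$. For $x<R$ the expectation is trivially at least $\varphi(x)=0$. Thus $\sum_{x\in\LL_n}\varphi(x)w_n(x)$ is non-decreasing in $n$. It is positive for some $n$, and it is at most $\M(w_n)/\theta$.

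\textbf{Step 4:} Now choose $\alpha$ as in the statement, so that $\M_n\to0$ by \eqref{Mw}. Suppose that $\mathcal N_n=O(n^{-\gamma})$ for some $\gamma\in[0,1/2]$; by Step 2 this holds with $\gamma=0$. Summing \eqref{rec1} along the times $A^jm$, $j\ge0$, we get
\begin{equation}\label{boot}
\M_m=O(m^{-\gamma-1/10})+o(m^{-1/2}).
\end{equation}
Put $\gamma':=\min(\gamma+1/10,1/2)$. Then \eqref{rec2} gives $n^{\gamma'}\mathcal N_n\le\frac12m^{\gamma'}\mathcal N_m+O(1)$, so $\mathcal N_n=O(n^{-\gamma'})$. After five rounds we reach $\gamma=1/2$. At this point \eqref{boot} reads $\M_m=o(m^{-1/2})$, and \eqref{rec2} shows that the finite number $\limsup\sqrt n\,\mathcal N_n$ is at most half of itself. Therefore $\|f_n\|_n=o(n^{-3/2})$, and \eqref{f} completes the proof.
\hfill$\Box$

\medskip
\textbf{Proof of Theorems \ref{thm1} and \ref{thm2}: } Take $\alpha$ as in Proposition \ref{key} and put $C_*:=\alpha-3\log\sigma$. Then $s_n=C_*-\frac32\log n$, and $y=y_{n,k}$ when $x=\theta(k-vn)$. Since $U$ is Lipschitz and \eqref{mu} holds, both theorems follow once we show that
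\[
\Delta_n:=\sup_{x\in\LL_n}|u_n(x)-U_n(x)|=o(n^{-1/2}).
\]
Let $m=\lceil n/2\rceil$. By Lemmas \ref{green} and \ref{duhamel} and Proposition \ref{key},
\[
|d_n(x)|\le\|d_m\|_\infty K_{m,n}1(x)+o(n^{-2})(1+y_+)=o(n^{-2})(1+y_+).
\]
Multiplying by $e^{-x}$ and using \eqref{E}, we obtain
\begin{equation}\label{right}
|u_n(x)-U_n(x)|\le o(n^{-1/2})(1+y_+)^3e^{-y}.
\end{equation}

It remains to treat very negative $y$. Let $q_e$ be the extinction probability. Then $U(-\infty)=1-q_e$, and $\E(N(q_e+\varepsilon)^{N-1})<1$ for some $\varepsilon>0$. By \eqref{right} and the monotonicity of $u_n$, there exists $y_1$ such that, for large $n$, both $u_n$ and $U_n$ exceed $1-q_e-\varepsilon$ when $y\le-y_1$. For $y\le-y_1-y_2$, the weights of $K_n$ therefore satisfy
\[
\E\sum_i\kappa_i(x)\le\E\big(N(q_e+\varepsilon)^{N-1}\big)+\E\big(N;\ \min_jV_j<-y_2\big)=:\lambda,
\]
and $\lambda<1$ if $y_2$ is large. In this region \eqref{lin} and \eqref{incr} give $|u_{n+1}-U_{n+1}|\le\lambda\Delta_n+O(1/n)$. Elsewhere we use \eqref{right}. Hence $\Delta_{n+1}\le\lambda\Delta_n+o(n^{-1/2})$, which implies $\Delta_n=o(n^{-1/2})$.
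\hfill$\Box$

\subsection{Non-vanishing of the oscillation}

\textbf{Proof of Theorem \ref{thm3}(i): } Fix $J\ge2$. We mark the objects attached to $\mathcal L_{J,\varepsilon}$ with a subscript $\varepsilon$; the operators $Q$ and $K[\cdot,\cdot]$ still refer to $\mathcal L$. We have
\[
Q_\varepsilon u=Qu-\varepsilon R_J(Qu),\qquad R_J(s):=s-\frac{1-(1-s)^J}J .
\]
Note that $0\le R_J(s)\le Js^2$ on $[0,1]$, and that $R_J(s)/s^2$ is a polynomial of degree exactly $J-2$.

\textbf{Step 1:} We expand $W_\varepsilon$ to first order. By Lemma \ref{tail}, $h_\varepsilon:=W-W_\varepsilon$ is bounded, and it tends to $0$ at $-\infty$. Put $K^\varepsilon:=K[U,U_\varepsilon]$ and $K^0:=K[U,U]$. By \eqref{lin},
\[
h_\varepsilon(y)=K^\varepsilon h_\varepsilon(y)+\varepsilon e^yR_J(QU_\varepsilon(y)).
\]
Lemma \ref{green} applies to the powers of $K^\varepsilon$, uniformly in $\varepsilon$. In particular $(K^\varepsilon)^jh_\varepsilon\to0$, so iterating the equation gives $h_\varepsilon\ge0$. Then $QU_\varepsilon\le U$, and the last term is $\lesssim\varepsilon e^{-\delta y_+}$. The first bound of Lemma \ref{green} now gives $h_\varepsilon\lesssim\varepsilon$. Put
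\[
F_\varepsilon(y):=h_\varepsilon(y)-K^0h_\varepsilon(y)=(K^\varepsilon-K^0)h_\varepsilon(y)+\varepsilon e^yR_J(QU_\varepsilon(y)).
\]
We have $K^0\le K^\varepsilon\le P$, and $U_\varepsilon\to U$ pointwise. By Lemma \ref{kill}(i) and dominated convergence,
\begin{equation}\label{Feps}
|F_\varepsilon(y)|\lesssim\varepsilon e^{-\delta y_+},\qquad\lim_{\varepsilon\downarrow0}\varepsilon^{-1}F_\varepsilon(y)=e^yR_J(U(y)).
\end{equation}

\textbf{Step 2:} We differentiate $a_\varepsilon$. Fix $y$, and let $\mathcal G:=\sum_{j\ge0}(K^0)^j$ be the Green kernel on $y+\ell\Z$. By Lemma \ref{green}, $\sum_{z\le R}\mathcal G(\cdot,z)\lesssim R^2$ for $R\ge1$. So along some sequence $k\to\infty$, the numbers $\mathcal G(y+k\ell,z)$ converge for all $z\in y+\ell\Z$, to limits $\gamma_y(z)\ge0$ that obey the same bound.

Let $h$ be bounded, and suppose that $F:=h-K^0h$ tends to $0$ at $-\infty$ and is $O(e^{-\delta z})$ at $+\infty$. Then $h=\mathcal GF$. The bound above controls both tails of this sum, so along our sequence
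\[
h(y+k\ell)\longrightarrow\sum_{z\in y+\ell\Z}\gamma_y(z)F(z).
\]
The choice $h=1_{[0,\infty)}$ shows that $\gamma_y\not\equiv0$. The choice $h=h_\varepsilon$, together with \eqref{Feps}, gives
\begin{equation}\label{deriv}
\lim_{\varepsilon\downarrow0}\frac{a(y)-a_\varepsilon(y)}\varepsilon=\sum_{z\in y+\ell\Z}\gamma_y(z)e^zR_J(U(z))=\int_{[0,1]}\frac{R_J(s)}{s^2}\,\varpi_y(\d s).
\end{equation}
Here $\varpi_y$ is the measure with mass $\gamma_y(z)e^zU(z)^2$ at the point $U(z)$, for each $z\in y+\ell\Z$. It is finite and non-zero, and it does not depend on $J$.

Since $U$ is strictly decreasing, $\varpi_0$ and $\varpi_{\ell/2}$ are carried by disjoint sets, so they are different. The functions $R_J(s)/s^2$, $J\ge2$, span all polynomials. By the Weierstrass theorem, for some $J$ the right-hand side of \eqref{deriv} takes different values at $y=0$ and $y=\ell/2$. For this $J$ and all small $\varepsilon>0$ we get $a_\varepsilon(0)\ne a_\varepsilon(\ell/2)$, and hence $\Omega_\varepsilon\not\equiv0$.
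\hfill$\Box$

\medskip
\textbf{Proof of Theorem \ref{thm3}(ii): } Here $e^{\psi(s)}=\frac16e^s+\frac13+\frac23e^{-s}$, so $v=0$ and $\ell=\theta=\log2$. The equation $QU=U$ reads
\[
U(y-\ell)=4U(y)+U(y)^2-4U(y+\ell).
\]
Thus the curve $\gamma(y):=(U(y),U(y+\ell))$ satisfies $\gamma(y-\ell)=H(\gamma(y))$, where
\[
H(z_1,z_2):=(4z_1+z_1^2-4z_2,\ z_1)
\]
is a polynomial automorphism of $\C^2$. Its differential $L$ at the fixed point $(0,0)$ has the double eigenvalue $2$. The fixed point $(1,1)$ is a saddle, with eigenvalues $3\pm\sqrt5$.

We use two classical facts about automorphisms of $\C^2$, see \cite{MNTU}. First, the repelling point $(0,0)$ has no resonances, so there is an injective holomorphic map $F:\C^2\to\C^2$ with $F(z)=z+O(|z|^2)$ at the origin and $H\circ F=F\circ L$. Second, the stable manifold of the saddle is the image of an injective holomorphic immersion $\Sigma:\C\to\C^2$ with $\Sigma(0)=(1,1)$.

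Suppose that $a$ is constant, and put $\gamma_0(y):=e^{-y}\big(y+a,\,(y+\ell+a)/2\big)$ for $y\in\C$. Then $\gamma_0(y-\ell)=L\gamma_0(y)$. For large real $y$, the difference $h:=F^{-1}\circ\gamma-\gamma_0$ satisfies $h(y+j\ell)=L^{-j}h(y)$, and $h(y)=o(e^{-y})$ by Lemma \ref{tail}. So $(2L^{-1})^jh(y)\to0$. Since $2L^{-1}$ is unipotent, this forces $h(y)=0$. Therefore $\gamma$ extends to the entire curve $F\circ\gamma_0$. This curve is an injective immersion of $\C$, because $y\mapsto(e^{-y},ye^{-y})$ is one.

There is no extinction in this example, so $D>0$ almost surely. Hence $\gamma(y)\to(1,1)$ as $\mathrm{Re}\,y\to-\infty$, uniformly in $|\mathrm{Im}\,y|\le1$. It follows that $\gamma$ maps a non-empty open set into the local stable manifold of $(1,1)$.

Let $\mathcal S$ be the Riemann surface of all germs of non-singular analytic curves in $\C^2$ that can be reached from this local manifold by analytic continuation. Both $\Sigma$ and $\gamma$ lift to injective holomorphic maps $\C\to\mathcal S$. The surface $\mathcal S$ is not compact, as it carries a non-constant holomorphic map to $\C^2$. By the uniformization theorem and Liouville's theorem, it is isomorphic to $\C$ or $\C\setminus\{0\}$. An injective entire function is affine, so both lifts are onto. Hence $\gamma(y)=(1,1)$ for some $y\in\C$. But then $\gamma(y-\ell)=H(1,1)=\gamma(y)$, which contradicts injectivity. So $a$ is not constant.
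\hfill$\Box$

\medskip
\textbf{Proof of Theorem \ref{thm3}(iii): } Suppose that $U^*$ and $c$ exist, and fix $y\in\R$. Along the multiples of $q$, the sequence $\frac32\log n-C_*$ tends to infinity with increments tending to zero. So there are multiples $n_j\to\infty$ of $q$ along which it converges to $y$ modulo $\theta$. Since $vn_j\in\Z$, there are integers $k_j$ with $y_{n_j,k_j}\to y$. Theorem \ref{thm1} gives $U^*(y)=U(y)$. As $y$ was arbitrary, $U^*=U$. Comparing with \eqref{rat} along $(n_j,k_j)$, we then get
\[
U'(y)\big(3\sqrt{2\pi}+\Omega(y)-c\big)=0 .
\]
Since $U'<0$, the function $\Omega$ is constant. It has mean zero, so $\Omega\equiv0$, a contradiction.
\hfill$\Box$

\medskip
\textbf{Proof of Theorem \ref{thm4}: } A law with displacements in $\{-1,0,1\}$ is the distribution $\mathbf p$ of the numbers $(N_{-1},N_0,N_1)$ of children with each displacement. The laws with $\E N^2<\infty$ form a complete metric space for the distance $\sum(1+N^2)|\mathbf p-\mathbf p'|$. Let $\mathcal O$ be the open subset on which $\E N>1$, $\E N_0>0$ and $0<\E N_1<1$. For such a law, $s\psi'(s)-\psi(s)$ increases strictly on $[0,\infty)$ from $-\log\E N<0$ to $-\log\E N_1>0$. So our assumptions hold on $\mathcal O$. The quantities $\theta$, $v$, $\sigma$ and $\P(M_n\ge k)$ are continuous there.

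Mixing a law with a small weight of the childless law lowers $v=\min_{s>0}\psi(s)/s$ strictly and continuously. Hence each level set of $v$ is closed and nowhere dense in $\mathcal O$, and the laws with rational speed are dense. By Theorem \ref{thm3}(i), the laws with rational speed and $\Omega\not\equiv0$ are dense as well.

For $j\ge1$, let $\mathcal F_j$ be the set of laws in $\mathcal O$ for which some $1$-Lipschitz function $U^*:\R\to[0,1]$ satisfies
\[
\Big|\P(M_n\ge k)-U^*\Big(\theta(k-vn)+\frac32\log n+\frac{3\sqrt{2\pi}}{\sigma\sqrt n}\Big)\Big|\le j\,\varepsilon_nn^{-1/2}\quad\mbox{for all }n\ge1,\ k\in\Z .
\]
By the Arzel\`a--Ascoli theorem, $\mathcal F_j$ is closed in $\mathcal O$. By Theorem \ref{thm3}(iii), it misses a dense set, so it is nowhere dense. Baire's theorem gives a law in $\mathcal O$ that has irrational speed and lies in no $\mathcal F_j$. Since $U(\cdot-C_*)$ is $1$-Lipschitz, this law has the required property.
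\hfill$\Box$

\begin{thebibliography}{99}\small

\bibitem{AR} L. Addario-Berry and B. Reed: Minima in branching random walks. \emph{Ann. Probab.} \textbf{37} (2009).

\bibitem{Ai} E. A\"{\i}d\'ekon: Convergence in law of the minimum of a branching random walk. \emph{Ann. Probab.} \textbf{41} (2013).

\bibitem{BBD} J. Berestycki, \'E. Brunet and B. Derrida: A new approach to computing the asymptotics of the position of Fisher-KPP fronts. \emph{Europhys. Lett.} \textbf{122} (2018).

\bibitem{BFRZ} C. Besse, G. Faye, J.-M. Roquejoffre and M. Zhang: The logarithmic Bramson correction for Fisher-KPP equations on the lattice $\Z$. \emph{Trans. Amer. Math. Soc.} \textbf{376} (2023).

\bibitem{BB} J. D. Biggins and N. H. Bingham: Near-constancy phenomena in branching processes. \emph{Math. Proc. Cambridge Philos. Soc.} \textbf{110} (1991).

\bibitem{BK04} J. D. Biggins and A. E. Kyprianou: Measure change in multitype branching. \emph{Adv. in Appl. Probab.} \textbf{36} (2004).

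\bibitem{BK05} J. D. Biggins and A. E. Kyprianou: Fixed points of the smoothing transform: the boundary case. \emph{Electron. J. Probab.} \textbf{10} (2005).

\bibitem{Br} M. Bramson: Maximal displacement of branching Brownian motion. \emph{Comm. Pure Appl. Math.} \textbf{31} (1978).

\bibitem{BDZ} M. Bramson, J. Ding and O. Zeitouni: Convergence in law of the maximum of nonlattice branching random walk. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} \textbf{52} (2016).

\bibitem{BIM} D. Buraczewski, A. Iksanov and B. Mallein: On the derivative martingale in a branching random walk. \emph{Ann. Probab.} \textbf{49} (2021).

\bibitem{De} J. Deny: Sur l'\'equation de convolution $\mu=\mu*\sigma$. \emph{S\'eminaire Brelot--Choquet--Deny} \textbf{4} (1959--1960).

\bibitem{EvS} U. Ebert and W. van Saarloos: Front propagation into unstable states: universal algebraic convergence towards uniformly translating pulled fronts. \emph{Physica D} \textbf{146} (2000).

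\bibitem{Fe} W. Feller: \emph{An Introduction to Probability Theory and Its Applications}, Vol. II, 2nd ed. Wiley, 1971.

\bibitem{Gr} C. Graham: Precise asymptotics for Fisher-KPP fronts. \emph{Nonlinearity} \textbf{32} (2019).

\bibitem{HNRR} F. Hamel, J. Nolen, J.-M. Roquejoffre and L. Ryzhik: A short proof of the logarithmic Bramson correction in Fisher-KPP equations. \emph{Netw. Heterog. Media} \textbf{8} (2013).

\bibitem{HRS} H. Hou, Y.-X. Ren and R. Song: Asymptotic expansion for branching killed Brownian motion with drift. arXiv preprint (2023).

\bibitem{Hu} Yuanyang Hu: Bramson correction and convergence to the critical wave for Fisher-KPP equations on $\Z^d$. arXiv:2609.10143.

\bibitem{HS} Yueyun Hu and Z. Shi: Minimal position and critical martingale convergence in branching random walks, and directed polymers on disordered trees. \emph{Ann. Probab.} \textbf{37} (2009).

\bibitem{KMT} J. Koml\'os, P. Major and G. Tusn\'ady: An approximation of partial sums of independent RV's, and the sample DF. II. \emph{Z. Wahrsch. Verw. Gebiete} \textbf{34} (1976).

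\bibitem{Li} T. Lindvall: \emph{Lectures on the Coupling Method}. Wiley, 1992.

\bibitem{MNTU} S. Morosawa, Y. Nishimura, M. Taniguchi and T. Ueda: \emph{Holomorphic Dynamics}. Cambridge University Press, 2000.

\bibitem{NRR} J. Nolen, J.-M. Roquejoffre and L. Ryzhik: Refined long-time asymptotics for Fisher-KPP fronts. \emph{Commun. Contemp. Math.} \textbf{21} (2019).

\bibitem{Us} S. Ushiki: Sur les liaisons-cols des syst\`emes dynamiques analytiques. \emph{C. R. Acad. Sci. Paris S\'er. A-B} \textbf{291} (1980).

\end{thebibliography}

\end{document}
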